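\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts,hyperref}

\title[Polynomial progressions on the real line]{Polynomial progressions on
the real line: power savings and sets of large Hausdorff dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{question}{Question}

\begin{document}

\begin{abstract}
Let $P_1,\dots,P_m$ be real polynomials with distinct degrees and no constant
terms. We show that the density of a subset of an interval decays
exponentially in the number of dyadic ranges of $t$ for which it contains no
progression $x,x+P_1(t),\dots,x+P_m(t)$. Hence the gap in Bourgain's nonlinear
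Roth theorem, and in its extension to longer progressions, is polynomial in
the density. The same argument shows that every Borel subset of the line of
Hausdorff dimension close enough to $1$ contains a progression
$x,x+t,x+t^2,\dots,x+t^m$ with $t>0$. No Fourier decay is assumed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bourgain's theorem}

By Lebesgue's density theorem, a subset of $\R$ of positive measure contains a
triple
\begin{equation}\label{eq:roth}
x,\quad x+t,\quad x+t^2
\end{equation}
for every small enough $t$. Bourgain~\cite{Bourgain} proved that $t$ can be
bounded from below in terms of the density alone. Write $|A|$ for the Lebesgue
measure of $A$. His theorem says that for every $\delta>0$ there is a
\emph{gap} $\gamma(\delta)>0$ such that, for $L\ge1$, every measurable
$A\subseteq[0,L]$ with $|A|\ge\delta L$ contains a triple~\eqref{eq:roth} with
$t\ge\gamma(\delta)L^{1/2}$.

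For sets of measure zero the basic problem is the following.

\begin{question}\label{q:dim}
Does every Borel subset of $\R$ of Hausdorff dimension close enough to~$1$
contain a triple~\eqref{eq:roth} with $t\ne0$?
\end{question}

For the linear pattern $x,x+t,x+2t$ the answer is no, by an example of
Keleti~\cite{Keleti}. For nonlinear triples there are positive results under
additional hypotheses, such as Fourier decay of a measure on the set; see
Fraser, Guo, and Pramanik~\cite{FGP} and Krause~\cite{Krause}. Kuca, Orponen,
and Sahlsten~\cite{KOS} showed that dimension alone forces the two-point
pattern $x,x+(t,t^2)$ in the plane, and Bruce and Pramanik~\cite{BP} extended
this to other curves. Their method is to magnify a piece of the set until it
resembles Lebesgue measure. On the line, magnification changes the coefficient
of $t^2$. Accordingly, Zhu~\cite{Zhu} obtains quadratic triples in a rescaled
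form, or under a hypothesis on Hausdorff content. Hong~\cite{Hong} treats
longer progressions in $\R/\Z$, where $t$ may be large. To our knowledge
Question~\ref{q:dim} has remained open, even for sets of dimension~$1$.

\subsection{Exponential decay}

The counterpart of Question~\ref{q:dim} for sets of positive measure concerns
the size of the gap. The set $[0,\delta L]$ shows that
$\gamma(\delta)\le\delta^{1/2}$.

\begin{question}\label{q:gap}
Can $\gamma(\delta)$ be taken polynomial in $\delta$?
\end{question}

Bourgain's proof gives a doubly exponentially small gap, as does its extension
by Durcik, Guo, and Roos~\cite{DGR}. More generally, let $m\ge2$ and let
$P_1,\dots,P_m$ be real polynomials without constant terms, of degrees
$1\le a_1<\dots<a_m=d$. A \emph{progression} is a configuration
\begin{equation}\label{eq:prog}
x,\quad x+P_1(t),\quad\dots,\quad x+P_m(t).
\end{equation}
Krause, Mirek, Peluse, and Wright~\cite{KMPW} extended Bourgain's theorem to
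all such progressions, for large $L$, with a gap of the form
$\exp(-\delta^{-O(1)})$. This is the best earlier bound that we know. It shows
that a subset of $[0,L]$ with no progression with $t\ge1$ has measure
$O(L/(\log L)^c)$.

We approach both questions through an analogue of a theorem of Oliveira and
Vallentin~\cite{OV}. They proved that a subset of a compact, connected,
rank-one symmetric space of dimension at least $2$ that avoids $N$ small and
widely separated distances has measure at most $2^{-N}$. Exponential decay in
Euclidean space had been found by Bukh~\cite{Bukh}. The mechanism in~\cite{OV}
is that an eigenfunction is almost constant at distances far below its
wavelength, and averages to almost zero at distances far above it. So it can
help to avoid only one of the distances. Geometrically decreasing weights then
make each distance cost a constant \emph{factor} in measure.

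We show that exponential decay also holds for progressions. A \emph{scale} is a number
$T=2^k$ with $k\in\Z$. A set \emph{avoids} the scale $T$ if it contains no
progression~\eqref{eq:prog} with $T\le t\le2T$.

\medskip\noindent
\textbf{Main result.}\enspace\emph{A subset of $[0,L]$ that avoids $N$ scales
between $1$ and $L^{1/d}$ has density at most $2^{1-cN}$, where $c>0$ depends
only on the polynomials. If the polynomials are monomials, then a Borel set
that avoids all small scales has Hausdorff dimension at most $1-\varepsilon$,
where $\varepsilon>0$ depends only on the degrees.}
\medskip

So both questions have a positive answer, for progressions of every length,
and the bound $L/(\log L)^c$ improves to $L^{1-c}$. The precise statements are
Theorem~\ref{thm:main}, Corollary~\ref{cor:gap}, and Theorem~\ref{thm:dim}.

The linear program of~\cite{OV} applies only to pairs of points, and the
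separation it needs grows with $N$, whereas we must use consecutive scales. We
therefore measure the cost of a scale by entropy. That a measure of
almost full entropy is almost uniform at most scales is a familiar principle
from the work of Hochman and Shmerkin~\cite{Hochman,HS}. Playing almost
uniformity against a smoothing inequality goes back to~\cite{Bourgain} and,
for fractals, to~\cite{KOS}.

The remaining difficulty is that one scale $T$ involves $m$ very different
lengths $T^{a_1},\dots,T^{a_m}$. Between these lengths the set may become very
sparse, so that no single magnification makes it look uniform. The main new
step is Lemma~\ref{lem:relative}, a smoothing inequality relative to a sparse
measure, in which nothing is lost between the $m$ lengths.

\subsection{Outline of the paper}

Section~\ref{sec:examples} contains two examples that limit what can be true.
Section~\ref{sec:smoothing} recalls the one deep result used for the main
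theorems, a smoothing inequality of Kosz, Mirek, Peluse, Wan, and
Wright~\cite{KMPWW}. The main theorems are proved in Section~\ref{sec:proof}.
In Section~\ref{sec:corners} a simpler form of the argument improves the
bounds of Christ, Durcik, and Roos~\cite{CDR} and of Bulj and
Kova\v{c}~\cite{BK} for nonlinear corners. Section~\ref{sec:questions} lists
what is left open.

\section{Counter-examples to stronger statements}
\label{sec:examples}

First, the decay cannot be faster than exponential. Suppose $P_1(t)=t$. The
set $[0,T)+3T\Z$ has density $1/3$ and has no two points with difference in
$[T,2T]$. Given $N$ scales, intersect independent random translates of the $N$
corresponding sets. For some choice of translates we get a subset of $[0,L]$
of measure at least $3^{-N}L$ that avoids all $N$ scales.

Second, the statement on dimension does not extend to all polynomials with
distinct degrees. We construct a compact set of dimension $1$ containing no
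triple $x,x+t,x+2t+t^2$ with $t\ne0$. The use of progression-free digit sets
is standard; compare~\cite{FSY}.

Let $M_n=n+10$ and $Q_n=M_1\cdots M_n$, with $Q_0=1$. By Behrend's
theorem~\cite{Behrend} there are nonempty sets $S_n\subseteq\Z\cap[0,M_n/10]$
of size $M_n^{1-o(1)}$ without nontrivial three-term arithmetic progressions.
Let
\[
E=\Bigl\{\,\sum_{n\ge1}s_n/Q_n : s_n\in S_n\,\Bigr\}.
\]
The mass distribution principle gives $\dim_H E=1$. Note that every tail
$\sum_{l>n}s_l/Q_l$ lies in $[0,1/(9Q_n)]$.

Suppose that $x$, $y=x+t$, and $z=x+2t+t^2$ lie in $E$, with $t\neq0$. Let $n$
be the first place where their digits are not all equal. These three digits do
not form an arithmetic progression, so $t^2=|x-2y+z|\ge7/(9Q_n)$. On the other
hand $|t|\le1/(9Q_{n-1})$. Together these give $M_n\ge63Q_{n-1}$, which is
false.

\section{The smoothing inequality}
\label{sec:smoothing}

Let $e_1,\dots,e_m$ be the standard basis of $\R^m$. The following is the
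Sobolev smoothing inequality of~\cite{KMPWW}, that is, the real case of their
multilinear Weyl inequality, with all exponents equal to $m$. The case
$(t,t^2)$, with a smooth cutoff in $t$, is due to Christ, Durcik, and
Roos~\cite{CDR}.

\begin{theorem}\label{thm:smoothing}
There are $C,\tau>0$, depending only on $P_1,\dots,P_m$, with the following
property. Let $T\ge1$, $\rho>0$, and
$F_1,\dots,F_m\in L^1(\R^m)\cap L^\infty(\R^m)$. Suppose that for some $i$ the
Fourier transform $\widehat{F_i}(\xi)$ vanishes whenever
$|\xi_i|\le\rho T^{-a_i}$. Then
\[
\int_{\R^m}\Bigl|\frac1T\int_T^{2T}\prod_{l=1}^mF_l(w+P_l(t)e_l)\,dt\Bigr|\,dw
\le C(\rho^{-\tau}+T^{-\tau})\prod_{l=1}^m\|F_l\|_{L^m}.
\]
\end{theorem}

For $\rho\le1$ this is just H\"older's inequality. The versions with averages
over $[0,T]$ and over $[T,2T]$ are equivalent, by subtraction in one direction
and dyadic decomposition in the other.

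We use the theorem in a rescaled form that does not mention the Fourier
transform.

\begin{defin}\label{def:smoothing}
Let $B\ge1$, $0<\sigma\le1$, and $1\le\Lambda\le\infty$. A Borel probability
measure $\nu$ on $\R^m$ is \emph{$(B,\sigma,\Lambda)$-smoothing} if the
following hold.
\begin{enumerate}
\item[(a)] It is supported in $[-1/(64m),1/(64m)]^m$, and each of its $m$
marginals has a density bounded by $B$.
\item[(b)] Let $\lambda$ be a real number with $1\le\lambda\le\Lambda$, and
let $F_1,\dots,F_m\colon\R^m\to[-1,1]$ be Borel functions. Suppose that for
some $i$ the integral of $F_i$ over every segment parallel to $e_i$ has
absolute value at most $1/\lambda$. Then
\[
\int_{[-1,1]^m}\Bigl|\int\prod_{l=1}^mF_l(u+v_le_l)\,d\nu(v)\Bigr|\,du
\le B\lambda^{-\sigma}.
\]
\end{enumerate}
\end{defin}

The hypothesis on $F_i$ in (b) holds if every line parallel to $e_i$ is
partitioned into intervals of length $1/\lambda$ on which $F_i$ has mean zero.
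Indeed, an initial or final part of such an interval contributes at most
$1/(2\lambda)$.

For $T>0$, let $L_i(T)$ be the least integer power of $2$ that is at least
$64m\max_{[T,2T]}|P_i|$. Let $\nu_T$ be the law of
$(P_i(t)/L_i(T))_{i=1}^m$ for $t$ uniform in $[T,2T]$.

\begin{lemma}\label{lem:nu}
There are $B$, $\sigma$, and $T_0\ge1$, depending only on the polynomials,
such that $\nu_T$ is $(B,\sigma,T)$-smoothing for all $T\ge T_0$. If the
polynomials are monomials, then $\nu_T$ is $(B,\sigma,\infty)$-smoothing for
all $T>0$, with $B$ and $\sigma$ depending only on the degrees.
\end{lemma}

\begin{proof}
For large $T$ we have $L_i(T)\asymp T^{a_i}$, and $|P_i'|\asymp T^{a_i-1}$ on
$[T,2T]$. This gives~(a).

For (b) we may set all $F_l$ to zero outside $[-2,2]^m$, which preserves the
hypothesis on $F_i$. Fix a Schwartz function $\varphi$ on $\R$ with
$\widehat\varphi=1$ on $[-1,1]$, and put $\rho=\lambda^{1/2}$. Let $F_i^\flat$
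be the convolution of $F_i$ in the $i$th variable with
$\rho\varphi(\rho\,\cdot)$. Integration by parts gives
$|F_i^\flat|\le\|\varphi'\|_1\rho/\lambda$, so $F_i^\flat$ contributes
$O(\lambda^{-1/2})$.

The function $F_i-F_i^\flat$ has bounded $L^1$ and $L^\infty$ norms, and its
Fourier transform vanishes for $|\xi_i|\le\rho$. Substitute $w_l=L_l(T)u_l$
and apply Theorem~\ref{thm:smoothing}. The Jacobians on the two sides cancel,
and the contribution is $O(\rho^{-\tau}+T^{-\tau})$. For $\lambda\le T$ this
proves (b) with $\sigma=\min\{\tau,1\}/2$.

For monomials, $\nu_T$ is the law of $(\kappa_is^{a_i})_{i=1}^m$ for $s$
uniform in $[1,2]$, where $1/(128m)<2^{a_i}|\kappa_i|\le1/(64m)$. Again (a) is
clear. Given any $\lambda\geq1$, argue as above, but apply
Theorem~\ref{thm:smoothing} to $t^{a_1},\dots,t^{a_m}$ with $\lambda$ in place
of $T$, substituting $w_l=\lambda^{a_l}u_l/\kappa_l$.
\end{proof}

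\section{A proof of the main theorems}
\label{sec:proof}

We now state our results precisely.

\begin{theorem}\label{thm:main}
Let $P_1,\dots,P_m$ be real polynomials without constant terms, of degrees
$1\le a_1<\dots<a_m=d$. There is $c>0$ such that the following holds for all
$L\ge1$. If a measurable set $A\subseteq[0,L]$ avoids $N$ distinct scales in
$[1,L^{1/d}]$, then
\[
|A|\le2^{1-cN}L.
\]
If the polynomials are monomials, the scales may lie anywhere in
$(0,L^{1/d}]$.
\end{theorem}

\begin{corollary}\label{cor:gap}
There is $C$, depending only on the polynomials, such that for $L\ge1$ every
measurable $A\subseteq[0,L]$ with $|A|\ge\delta L>0$ contains a
progression~\eqref{eq:prog} with
\[
t\ge(\delta/2)^CL^{1/d},
\]
provided that the right-hand side is at least $1$. For monomials this proviso
is not needed. Moreover, if $A$ contains no progression with $t\ge1$, then
$|A|\le2L^{1-c/d}$.
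\end{corollary}

\begin{theorem}\label{thm:dim}
For all integers $1\le a_1<\dots<a_m$ there is $\varepsilon>0$ with the
following property. Let $E\subseteq\R$ be a Borel set with
$\dim_HE>1-\varepsilon$, and let $\alpha_1,\dots,\alpha_m$ be nonzero reals.
Then $E$ contains progressions
\[
x,\quad x+\alpha_1t^{a_1},\quad\dots,\quad x+\alpha_mt^{a_m}
\]
with $t>0$ arbitrarily small.
\end{theorem}

An \emph{interval of level} $n\ge0$ is an interval $[k2^{-n},(k+1)2^{-n})$
with $k\in\Z$. We write $I_n(x)$ for the one that contains $x$. Given a Borel
probability measure $\mu$ with compact support in $[0,1)$ and a number
$0<\eta<1/2$, put $f_n(x)=2^n\mu(I_n(x))$. The set of points that are
\emph{regular} at level $n$ is
\begin{equation}\label{eq:G}
G_n=\{\,x : f_n(x)\ge\eta\text{ and }
2^{-\eta r}f_{n+r}(x)\le f_n(x)\text{ for all }r\ge0\,\}.
\end{equation}
The level $n$ is \emph{$\eta$-good} if $\mu(G_n)\ge1-2\eta$, and
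\emph{$\eta$-bad} otherwise.

The theorems follow from two lemmas. The first says that bad levels are
expensive. The second says that any $m$ good levels carry a progression,
however far apart they are.

\begin{lemma}\label{lem:levels}
Let $D\ge1$.
\begin{enumerate}
\item[(i)] If $\mu$ has a density bounded by $D$, then at most
$24\eta^{-4}\log_2D$ levels are $\eta$-bad.
\item[(ii)] Let $0<\varepsilon<\eta/2$, and suppose
$\mu(I)\le D|I|^{1-\varepsilon}$ for all intervals $I$. Then for all large
$M$, at most $24\eta^{-4}(2\varepsilon M+\log_2D)$ levels $n<M$ are
$\eta$-bad.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:good}
Given $m$, $B$, and $\sigma$, there are $0<\eta<1/2$ and $C_0$ with the
following property. Let $\nu$ be $(B,\sigma,\Lambda)$-smoothing and let
$n_1,\dots,n_m$ be $\eta$-good levels for $\mu$. Suppose that either
$\Lambda=\infty$, or $\mu$ has a density bounded by $D$ and
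$\Lambda\ge(2D)^{C_0}$. Then there are $x\in\supp\mu$ and $v\in\supp\nu$ such
that
\[
x+2^{-n_i}v_i\in\supp\mu\qquad\text{for }i=1,\dots,m.
\]
\end{lemma}

We deduce the theorems first and prove the lemmas afterwards. In both
deductions $B$, $\sigma$, $T_0$ come from Lemma~\ref{lem:nu}, and $\eta$,
$C_0$ from Lemma~\ref{lem:good}.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:gap}]
Implied constants depend only on the polynomials. Let $|A|=\delta L>0$. Choose
a compact $A'\subseteq A$ with $|A'|\ge\delta L/2$, and a power of two $R$
with $L<R\le2L$. Let $\mu$ be normalized Lebesgue measure on $A'/R$. Its
density is at most $D=4/\delta$.

For a scale $T$ in the allowed range put $n_i(T)=\log_2(R/L_i(T))$. We discard
three kinds of scales.

First, unless the polynomials are monomials, discard the scales with
$1\le T<\max\{T_0,(2D)^{C_0}\}$. There are $O(\log(2/\delta))$ of them. For
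the remaining scales $L_i(T)\asymp T^{a_i}$.

Second, discard the scales for which some $n_i(T)$ is negative. Since
$L_i(T)=O(\max\{T,T^d\})$, $T\le L^{1/d}$, and $L\ge1$, there are $O(1)$ of
them.

Third, discard the scales for which some $n_i(T)$ is $\eta$-bad. Each level
equals $n_i(T)$ for $O(1)$ pairs $(i,T)$. By Lemma~\ref{lem:levels}(i) we lose
$O(\log(2/\delta))$ scales.

For every other scale $T$, Lemma~\ref{lem:good} applies to $\nu_T$ and the
levels $n_i(T)$. Multiplying by $R$, we get a progression in $A'$ with
$t\in[T,2T]$. Hence $N\le c^{-1}\log_2(2/\delta)$ for a suitable $c>0$, which
is the theorem.

For the corollary take $C=c^{-1}+2$. The interval
$[(\delta/2)^CL^{1/d},L^{1/d}]$ contains more than $c^{-1}\log_2(2/\delta)$
scales, so $A$ does not avoid them all. The last assertion holds because
$[1,L^{1/d}]$ contains at least $d^{-1}\log_2L$ scales.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
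Take $P_i(t)=\alpha_it^{a_i}$ and $d=a_m$. Here $\eta$ depends only on the
degrees. Put $\varepsilon=\eta^4/(100md)$. By Frostman's lemma
\cite[Theorem~8.8]{Mattila}, some compact subset of $E$ carries a probability
measure $\mu$ with $\mu(I)\le D|I|^{1-\varepsilon}$ for some $D$ and all
intervals $I$. After restricting, normalizing, and translating, we may assume
that $\supp\mu\subseteq[0,1)$.

Put $n_i(k)=-\log_2L_i(2^{-k})$, so that $n_i(k)=a_ik+n_i(0)$. Let $K$ be
large and apply Lemma~\ref{lem:levels}(ii) with $M=dK+O(1)$. The number of
$k\in\{1,\dots,K\}$ for which some $n_i(k)$ is negative or $\eta$-bad is at
most
\[
48md\,\eta^{-4}\varepsilon K+O(1)<K/2.
\]
For every other $k$, Lemma~\ref{lem:good} with $\nu=\nu_{2^{-k}}$ and
$\Lambda=\infty$ gives a progression in $\supp\mu$ with
$2^{-k}\le t\le2^{1-k}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:levels}]
Let $h_n=\int\log_2f_n\,d\mu$, so that $h_0=0$. The function
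$X_n=\log_2(f_n/f_{n-1})$ is defined $\mu$-almost everywhere and is at
most~$1$. Suppose an interval of level $n-1$ divides its mass between its
halves in the proportions $(1\pm\theta)/2$, where $0\le\theta\le1$. Then the
$\mu$-average of $X_n$ on it is
\[
\tfrac12\bigl((1+\theta)\log_2(1+\theta)+(1-\theta)\log_2(1-\theta)\bigr)
\ge\frac{\theta^2}{2\ln2}.
\]
If $X_n>\eta/2$ somewhere on the interval, then $\theta>(\eta\ln2)/2$, and
this average is at least $\eta^2/12$. Therefore
\begin{equation}\label{eq:jump}
\mu(X_n>\eta/2)\le12\eta^{-2}(h_n-h_{n-1}).
\end{equation}

Let $U_{n,M}$ be the set of $x$ such that $f_{n+r}(x)>2^{\eta r}f_n(x)$ for
some $1\le r\le M-n$. For such $x$ and $r$, more than $\eta r/2$ of the
indices $l\in(n,n+r]$ satisfy $X_l(x)>\eta/2$.

Fix $x$. Take the least $n$ with $x\in U_{n,M}$ and a corresponding $r$, then
the least $n'\ge n+r$ with $x\in U_{n',M}$, and so on. The ranges $[n,n+r)$ so
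obtained are disjoint and cover all $n$ with $x\in U_{n,M}$. Thus
\[
\#\{n : x\in U_{n,M}\}\le2\eta^{-1}\#\{1\le l\le M : X_l(x)>\eta/2\}.
\]
Integrating and using~\eqref{eq:jump}, we get
\begin{equation}\label{eq:maximal}
\sum_{n<M}\mu(U_{n,M})\le24\eta^{-3}h_M.
\end{equation}
Note also that $\mu(f_n<\eta)\le\eta$ for every $n$.

In case (i) we have $h_M\le\log_2D$. A bad level $n$ satisfies
$\mu(U_{n,M})>\eta$ for all large $M$, so~\eqref{eq:maximal} gives the result.

In case (ii) we have $f_n\le D2^{\varepsilon n}$. If $n<M$ and $n+r>2M$, then
$r>M>n$. So $f_{n+r}\le D2^{2\varepsilon r}\le\eta2^{\eta r}$ once $M$ is
large. Hence the complement of $G_n$ lies in $\{f_n<\eta\}\cup U_{n,2M}$, and
a bad level $n<M$ satisfies $\mu(U_{n,2M})>\eta$. Now
use~\eqref{eq:maximal} with $h_{2M}\le2\varepsilon M+\log_2D$.
\end{proof}

For the rest of this section, fix a $(B,\sigma,\Lambda)$-smoothing measure
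$\nu$ and levels $n_1,\dots,n_m$. Write $\ell_i=2^{-n_i}$ and
$G=G_{n_1}\cap\dots\cap G_{n_m}$. For bounded Borel functions $g_i$ on $\R$
put
\[
\Phi(g_1,\dots,g_m)(x)=\int\prod_{i=1}^mg_i(x+\ell_iv_i)\,d\nu(v).
\]
Lemma~\ref{lem:good} rests on the following estimates. The point
of~\eqref{eq:relative} is that it depends neither on the levels nor on any
bound for the density of $\mu$.

\begin{lemma}\label{lem:relative}
Let $j\ge0$ be an integer with $\lambda=2^j\le\Lambda$. Let
$g_1,\dots,g_m\colon\R\to[-1,1]$ be Borel functions, and suppose that for some
$i_0$ the function $g_{i_0}$ has mean zero on every interval of level
$n_{i_0}+j$. Then
\begin{equation}\label{eq:plain}
\int_0^1|\Phi(g_1,\dots,g_m)|\,dx\le2B\lambda^{-\sigma}.
\end{equation}
If moreover each $g_i$ is constant on the intervals of level $n_i+j+1$, then
\begin{equation}\label{eq:relative}
\int_G|\Phi(g_1,\dots,g_m)|\,d\mu\le C_1\lambda^{2m\eta-\sigma},
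\end{equation}
where $C_1$ depends only on $m$ and $B$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
We normalize $\mu$ separately at each of the $m$ levels. Let $\omega_i$ be the
restriction of the measure $f_{n_i}^{-1}\,d\mu$ to $G_{n_i}$, and put
\[
g_{i,j}(x)=2^{n_i+j}\omega_i(I_{n_i+j}(x)),\qquad
Z_j=\int_G\Phi(g_{1,j},\dots,g_{m,j})\,d\mu.
\]
On an interval of level $n_i+j$ that misses $G_{n_i}$ we have $g_{i,j}=0$. On
one that meets it we have $g_{i,j}\le f_{n_i+j}/f_{n_i}\le2^{\eta j}$. So
everywhere
\begin{equation}\label{eq:gbound}
0\le g_{i,j}\le2^{\eta j}.
\end{equation}

The difference $g_{i,j+1}-g_{i,j}$ is bounded by $2^{\eta(j+1)}$ and has mean
zero on every interval of level $n_i+j$. Assume $\eta\le\sigma/(6m)$. Changing
one function at a time and using~\eqref{eq:relative}, we get for
$2^j\le\Lambda$
\[
|Z_{j+1}-Z_j|\le mC_12^{m\eta(j+1)}2^{(2m\eta-\sigma)j}
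\le2mC_12^{-\sigma j/2}.
\]
Choose $j_0$ so that the sum of the right-hand side over $j\ge j_0$ is at most
$1/4$. This choice does not depend on $\eta$.

Next we show that $Z_{j_0}\ge3/4$ if $\eta$ is small. Let $b$ be the integer
with $32m\le2^b<64m$, and assume $\eta b\le1$. Remove from $G$ the points $x$
that, for some $i$, lie in the first or last interval of level $n_i+b$ inside
$I_{n_i}(x)$. Call the remaining set $G'$. If such an end interval of $I$
meets $G_{n_i}$, then its mass is at most
$2^{(\eta-1)b}\mu(I)\le\mu(I)/(16m)$. Since the levels are good,
\[
\mu(G')\ge1-2m\eta-1/8.
\]

Let $x\in G'$ and $I=I_{n_i}(x)$. Then $x+\ell_iv_i\in I$ for all
$v\in\supp\nu$. By Definition~\ref{def:smoothing}(a) and~\eqref{eq:gbound},
\[
\int(1-g_{i,j_0})_+(x+\ell_iv_i)\,d\nu(v)
\le\frac B{|I|}\int_I(2^{\eta j_0}-g_{i,j_0})
=B\Bigl(2^{\eta j_0}-\frac{\mu(I\cap G_{n_i})}{\mu(I)}\Bigr).
\]
The right-hand side is nonnegative for every $I$ of positive mass, and its
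$\mu$-integral over all $x$ is at most $B(2^{\eta j_0}-1+2\eta)$. Since
$\prod_iz_i\ge1-\sum_i(1-z_i)_+$ for nonnegative $z_i$, we obtain
\[
Z_{j_0}\ge7/8-2m\eta-mB(2^{\eta j_0}-1+2\eta).
\]
Now fix $\eta$ so small that this is at least $3/4$. Then
\begin{equation}\label{eq:Z}
Z_j\ge1/2\qquad\text{whenever }j\ge j_0\text{ and }2^j\le\Lambda.
\end{equation}

Suppose $\Lambda=\infty$. By~\eqref{eq:Z}, for every $j\ge j_0$ there are
$x\in\supp\mu$ and $v\in\supp\nu$ with $g_{i,j}(x+\ell_iv_i)>0$ for all $i$.
Then each $x+\ell_iv_i$ is within $2^{-j}$ of $\supp\mu$. Both supports are
compact, so a limit point of these pairs $(x,v)$ is as required.

Suppose instead that $\mu$ has a density bounded by $D$. Then $\omega_i$ has a
Borel density $w_i$ with $0\le w_i\le D/\eta$ that vanishes outside
$\supp\mu$. The function $g_{i,j}$ is the average of $w_i$ on the intervals of
level $n_i+j$. By~\eqref{eq:plain}, for $2^j\le\Lambda$,
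\[
\Bigl|\int_G\Phi(w_1,\dots,w_m)\,d\mu-Z_j\Bigr|
\le2mBD(D/\eta)^m2^{-\sigma j}.
\]
If $C_0$ is large enough, the right-hand side is less than $1/2$ for some
$j\ge j_0$ with $2^j\le(2D)^{C_0}$. By~\eqref{eq:Z} the integral on the left
is then positive, which gives the required $x$ and~$v$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:relative}]
Write $H=|\Phi(g_1,\dots,g_m)|$. For $x_0\in\R$, apply
Definition~\ref{def:smoothing}(b) to $F_i(u)=g_i(x_0+\sum_l\ell_lu_l)$. This
gives
\[
\int_{[-1,1]^m}H\Bigl(x_0+\sum_l\ell_lu_l\Bigr)\,du\le B\lambda^{-\sigma}.
\]
Integrating over $x_0\in[-m,m+1]$ yields
$2^m\int_0^1H\le(2m+1)B\lambda^{-\sigma}$, and~\eqref{eq:plain} follows.

We turn to~\eqref{eq:relative}. Definition~\ref{def:smoothing} is invariant
under permutations of the coordinates, so we may assume $n_1\le\dots\le n_m$.
Define functions on $\R$ by $K_m=H$ and, for $i=m,\dots,1$,
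\[
K_i^*(x)=\sup_{I_{n_i+2j}(x)}K_i,\qquad
K_{i-1}(x)=\frac1{\ell_i}\int_{I_{n_i}(x)}K_i^*.
\]
One may think of the binary digits of a point as being chosen in order. The
$2j$ digits that follow each $n_i$ are random, and all other digits are chosen
by an opponent who wants $H$ to be large. Claim~A compares $\mu$ with this
opponent, and Claim~B shows that the opponent gains little. Together they
prove~\eqref{eq:relative}.

\medskip\noindent
\emph{Claim A.\enspace We have $\int_GH\,d\mu\le\lambda^{2m\eta}\sup K_0$.}

\medskip\noindent
\emph{Proof.}\enspace Put $q_i=\min\{n_i+2j,n_{i+1}\}$ for $i<m$, and
$q_m=n_m+2j$. The function $K_i^*$ is constant on the intervals of level
$q_i$. This is clear if $q_i=n_i+2j$. Otherwise $q_i=n_{i+1}<n_i+2j$, and then
$K_i$ is constant on the intervals of level $q_i$ and $K_i^*=K_i$.

Let $W_0=\R$ and
\[
W_i=\{\,x : f_{q_l}(x)\le\lambda^{2\eta}f_{n_l}(x)
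\text{ for }l=1,\dots,i\,\}.
\]
Since $0\le q_l-n_l\le2j$, we have $G\subseteq W_m$. The set $W_{i-1}$ is a
union of intervals of level $n_i$, and $W_i$ is a union of intervals of level
$q_i$.

Let $I\subseteq W_{i-1}$ have level $n_i$. Every interval
$J\subseteq I\cap W_i$ of level $q_i$ satisfies
$\mu(J)\le\lambda^{2\eta}\mu(I)|J|/|I|$. Summing over these $J$, we get
\[
\int_{I\cap W_i}K_i\,d\mu\le\lambda^{2\eta}\frac{\mu(I)}{|I|}\int_IK_i^*
=\lambda^{2\eta}\int_IK_{i-1}\,d\mu.
\]
Hence $\int_{W_i}K_i\,d\mu\le\lambda^{2\eta}\int_{W_{i-1}}K_{i-1}\,d\mu$.
Apply this for $i=m,\dots,1$.\hfill$\lhd$

\medskip\noindent
\emph{Claim B.\enspace We have $\sup K_0\le C_1\lambda^{-\sigma}$.}

\medskip\noindent
\emph{Proof.}\enspace In each interval of level $n_i+2j$ choose a point at
which $K_i$ is at least half its supremum over that interval. Let $p_i(x)$ be
the point chosen in $I_{n_i+2j}(x)$. Then $p_i$ is a step function and
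$|p_i(x)-x|\le\ell_i\lambda^{-2}$. Since
$I_{n_i}(x)\subseteq[x-\ell_i,x+\ell_i]$,
\begin{equation}\label{eq:step}
K_{i-1}(x)\le2\int_{-1}^1K_i(p_i(x+\ell_iu_i))\,du_i.
\end{equation}

Fix $x_0\in\R$. For $u\in\R^m$ define $x_i$ and $y_i$ recursively by
\[
x_i=p_i(x_{i-1}+\ell_iu_i)=x_{i-1}+\ell_iu_i+y_i.
\]
Then $|y_i|\le\ell_i\lambda^{-2}$, and $y_i$ is a Borel function of
$u_1,\dots,u_i$ only. Iterating~\eqref{eq:step} gives
\begin{equation}\label{eq:K0}
K_0(x_0)\le2^m\int_{[-1,1]^m}H(x_m(u))\,du.
\end{equation}

Now put
\[
F_i(u)=g_i\Bigl(x_0+\sum_{l=1}^m\ell_lu_l+\sum_{l<i}y_l(u)\Bigr).
\]
The last sum does not depend on $u_i$. So on every line parallel to $e_i$ the
function $F_i$ is a translate of $g_i(\ell_i\,\cdot)$. In particular $F_{i_0}$
satisfies the hypothesis of Definition~\ref{def:smoothing}(b). For the same
reason,
\[
F_i(u+v_ie_i)=g_i\Bigl(x_m(u)+\ell_iv_i-\sum_{l\ge i}y_l(u)\Bigr).
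\]

Here $|\sum_{l\ge i}y_l|\le m\ell_i\lambda^{-2}$, because $\ell_l\le\ell_i$
for $l\ge i$. Hence $F_i(u+v_ie_i)=g_i(x_m(u)+\ell_iv_i)$ unless
$x_m(u)+\ell_iv_i$ is within $m\ell_i\lambda^{-2}$ of a multiple of
$\ell_i/(2\lambda)$. For fixed $u$, the exceptional $v_i\in[-1/2,1/2]$ form a
set of measure at most $4m/\lambda$. So this event has $\nu$-probability at
most $4mB/\lambda$. Taking all $i$ into account,
\[
H(x_m(u))\le\Bigl|\int\prod_{i=1}^mF_i(u+v_ie_i)\,d\nu(v)\Bigr|
+\frac{8m^2B}{\lambda}.
\]
Insert this into~\eqref{eq:K0} and use Definition~\ref{def:smoothing}(b).
Since $\sigma\le1$, the claim follows with
$C_1=2^mB(1+2^{m+3}m^2)$.\hfill$\lhd$

\medskip
This completes the proof of the lemma.
\end{proof}

\section{Corners}
\label{sec:corners}

A \emph{corner} is a configuration $x,x+z_1e_1,\dots,x+z_me_m$ in $\R^m$.
Christ, Durcik, and Roos~\cite{CDR} found corners with $z=(t,t^2)$ in every
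subset of $[0,1]^2$ of measure $\delta$, with a doubly exponentially small
lower bound for $t$. Bulj and Kova\v{c}~\cite{BK} studied the supremum $M(R)$
of the measures of subsets of $[0,R]^2$ that contain no corner with
$z=(t,1/t)$, $t>0$. They proved that
\[
cR\log R\le M(R)\le CR^2(\log\log R/\log R)^{1/4}.
\]
For corners we do not obtain power savings, but we do obtain quasi-polynomial
bounds.

\begin{theorem}\label{thm:corners}
\begin{enumerate}
\item[(i)] For all integers $1\le a_1<\dots<a_m$ there is $C$ such that every
subset of $[0,1]^m$ of measure $\delta>0$ contains a corner with
$z=(t^{a_1},\dots,t^{a_m})$ and $t\ge\exp(-C\log^2(2/\delta))$.
\item[(ii)] There are $C,c>0$ such that
$M(R)\le CR^2\exp(-c\sqrt{\log R})$ for all $R\ge2$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:corners}
Let $A\subseteq[0,1)^m$ be compact, of measure $\delta>0$. Given $B$ and
$\sigma$, there is a set of $O_{m,B,\sigma}(\log^2(2/\delta))$ exceptional
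levels with the following property. If $\nu$ is $(B,\sigma,\infty)$-smoothing
and none of the levels $n_1,\dots,n_m$ is exceptional, then $A$ contains a
corner with $z_i=2^{-n_i}v_i$ for some $v\in\supp\nu$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:corners}]
We may pass to a compact subset of at least half the measure. For (i), apply
Lemma~\ref{lem:corners} to $\nu_{2^{-k}}$ and the levels $n_i(k)$ from the
proof of Theorem~\ref{thm:dim}. For some $k=O(\log^2(2/\delta))$ these levels
are all nonnegative and not exceptional.

For (ii) we use \cite[Lemma~5]{BK}. It states that, for a fixed smooth
probability density $\zeta$ supported in $[1/2,2]$, there is $\tau>0$ with
\begin{multline*}
\Bigl|\iiint\phi_0(x,y)\phi_1(x+s,y)\phi_2(x,y+1/s)\zeta(s)\,dx\,dy\,ds\Bigr|\\
\le C\|\phi_0\|_\infty
\prod_{i=1}^2\bigl\|(1+\xi_i^2)^{-\tau/2}\widehat{\phi_i}(\xi)\bigr\|_2
\end{multline*}
for all bounded measurable real functions $\phi_0,\phi_1,\phi_2$ supported in
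$[-10,10]^2$.

Suppose that $|\phi_i|\le1$ and that the integrals of $\phi_i$ over segments
parallel to $e_i$ are $O(1/\lambda)$. Integration by parts shows that its
Fourier transform in the $i$th variable is $O((1+|\xi_i|)/\lambda)$. Splitting
at $|\xi_i|=\lambda^{1/2}$, we see that the corresponding norm above is
$O(\lambda^{-1/4}+\lambda^{-\tau/2})$. Cover $[-256,256]^2$ by unit squares,
apply the inequality to each of them after a translation, and rescale. It
follows that the law $\nu$ of $2^{-8}(s,1/s)$, where $s$ has density $\zeta$,
is $(B,\sigma,\infty)$-smoothing for some $B$ and $\sigma$.

We may assume $R=2^w$ with $w$ a large integer. Take a subset of $[0,R]^2$ of
density $\delta$ without the corners in question, and scale it by $1/R$. For
$|k|\le w-8$, the levels $n_1=w-8-k$ and $n_2=w-8+k$ correspond to $t=2^ks$.
So one of them is exceptional for each such $k$. Hence
$w=O(\log^2(2/\delta))$, which is (ii).
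\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corners}]
Let $f=\one_A/\delta$. Let $f_{i,n}(x)$ be the average of $f$ as the $i$th
coordinate runs through $I_n(x_i)$, the others being fixed. The numbers
$h_{i,n}=\int f_{i,n}\ln f_{i,n}$ lie in $[0,\ln(1/\delta)]$. The difference
$h_{i,n+j}-h_{i,n}$ is the relative entropy of $f_{i,n+j}$ with respect to
$f_{i,n}$. So Pinsker's inequality gives
\[
\sum_{n\ge0}\|f_{i,n+j}-f_{i,n}\|_1^2
\le2\sum_{n\ge0}(h_{i,n+j}-h_{i,n})\le2j\ln(1/\delta).
\]
Put $\kappa=1/(16mB)$, and let $b$ be the integer with $32m\le2^b<64m$. Take
the least $j\ge b$ with
\begin{equation}\label{eq:j}
mB\delta^{-m-1}2^{-\sigma j}<\tfrac12(\kappa/2)^m.
\end{equation}
Call $n$ exceptional if $\|f_{i,n+j}-f_{i,n}\|_1>\kappa$ for some $i$. Since
$j=O(\log(2/\delta))$, the number of exceptional levels is as claimed.

Suppose no $n_i$ is exceptional, and put $\ell_i=2^{-n_i}$. Choose $x$ with
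density $f$ and, independently, $v$ with law $\nu$. For each $i$ consider
three events.

The first is that $x_i$ lies in the first or last interval of level $n_i+b$
inside $I_{n_i}(x_i)$. It has probability at most $2^{1-b}+\kappa$. The second
is that $f_{i,n_i}(x)<\kappa$. It has probability at most $\kappa$. The third
is that the first fails and $f_{i,n_i+j}(x+\ell_iv_ie_i)<f_{i,n_i}(x)/2$. By
Definition~\ref{def:smoothing}(a), it has probability at most
\[
B\int_{\{f_{i,n_i+j}<f_{i,n_i}/2\}}f_{i,n_i}\le2B\kappa.
\]
These $3m$ probabilities add up to less than $1/2$. Therefore
\[
\iint f(x)\prod_{i=1}^mf_{i,n_i+j}(x+\ell_iv_ie_i)\,d\nu(v)\,dx
\ge\tfrac12(\kappa/2)^m.
\]

Replace the functions $f_{i,n_i+j}$ by $f$, one at a time. To bound the
change, partition $[0,1)^m$ into boxes with sides $\ell_1,\dots,\ell_m$,
rescale each box to the unit cube, and apply
Definition~\ref{def:smoothing}(b) with $\lambda=2^j$. The total change is at
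most the left-hand side of~\eqref{eq:j}. So the integral stays positive, and
$A$ contains the required corner.
\end{proof}

\section{Some questions}
\label{sec:questions}

\begin{enumerate}
\item Our exponents are very small and we have not computed them. What is the
dimension threshold for the pattern~\eqref{eq:roth}, and what is the best
exponent in Corollary~\ref{cor:gap}?

\item Theorem~\ref{thm:dim} is proved for monomials, and by
Section~\ref{sec:examples} distinct degrees alone are not enough. Does it hold
for all polynomials with distinct orders of vanishing at $0$? By
Lemmas~\ref{lem:levels} and~\ref{lem:good}, it would suffice that $\nu_T$ be
$(B,\sigma,\infty)$-smoothing uniformly for small $T$.

\item Is $M(R)=O(R^{2-c})$ for some $c>0$? Claim~B uses that $g_i$ hardly
notices the choices made at finer levels, and we know no substitute for this
in the case of corners.
\end{enumerate}

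\begin{thebibliography}{99}

\bibitem{Behrend} F.A.~Behrend, On sets of integers which contain no three
terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. USA} 32 (1946),
331--332.

\bibitem{Bourgain} J.~Bourgain, A nonlinear version of Roth's theorem for sets
of positive density in the real line, \emph{J. Analyse Math.} 50 (1988),
169--181.

\bibitem{BP} B.B.~Bruce and M.~Pramanik, Two-point patterns determined by
curves, arXiv preprint, 2023.

\bibitem{Bukh} B.~Bukh, Measurable sets with excluded distances, \emph{Geom.
Funct. Anal.} 18 (2008), 668--697.

\bibitem{BK} A.~Bulj and V.~Kova\v{c}, On hyperbolic corners and unit-area
triangles in planar sets of large measure, arXiv:2605.30033.

\bibitem{CDR} M.~Christ, P.~Durcik, and J.~Roos, Trilinear smoothing
inequalities and a variant of the triangular Hilbert transform, \emph{Adv.
Math.} 390 (2021), 107863.

\bibitem{DGR} P.~Durcik, S.~Guo, and J.~Roos, A polynomial Roth theorem on the
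real line, \emph{Trans. Amer. Math. Soc.} 371 (2019), 6973--6993.

\bibitem{FSY} J.M.~Fraser, P.~Shmerkin, and A.~Yavicoli, Improved bounds on
the dimensions of sets that avoid approximate arithmetic progressions,
\emph{J. Fourier Anal. Appl.} 27 (2021).

\bibitem{FGP} R.~Fraser, S.~Guo, and M.~Pramanik, Polynomial Roth theorems on
sets of fractional dimensions, \emph{Int. Math. Res. Not.} (2022).

\bibitem{Hochman} M.~Hochman, On self-similar sets with overlaps and inverse
theorems for entropy, \emph{Ann. of Math.} 180 (2014), 773--822.

\bibitem{HS} M.~Hochman and P.~Shmerkin, Local entropy averages and
projections of fractal measures, \emph{Ann. of Math.} 175 (2012), 1001--1059.

\bibitem{Hong} G.-D.~Hong, Polynomial Szemer\'edi for sets with large
Hausdorff dimension on the torus, arXiv preprint, 2025.

\bibitem{Keleti} T.~Keleti, A 1-dimensional subset of the reals that
intersects each of its translates in at most a single point, \emph{Real Anal.
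Exchange} 24 (1998/99), 843--844.

\bibitem{KMPWW} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan, and J.~Wright, The
multilinear circle method and a question of Bergelson, arXiv:2411.09478.

\bibitem{Krause} B.~Krause, A non-linear Roth theorem for fractals of
sufficiently large dimension, arXiv preprint, 2019.

\bibitem{KMPW} B.~Krause, M.~Mirek, S.~Peluse, and J.~Wright, Polynomial
progressions in topological fields, \emph{Forum Math. Sigma} 12 (2024).

\bibitem{KOS} B.~Kuca, T.~Orponen, and T.~Sahlsten, On a continuous
S\'ark\"ozy-type problem, \emph{Int. Math. Res. Not.} (2023).

\bibitem{Mattila} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean
Spaces}, Cambridge University Press, 1995.

\bibitem{OV} F.M.~de Oliveira Filho and F.~Vallentin, A quantitative version
of Steinhaus' theorem for compact, connected, rank-one symmetric spaces,
arXiv:1005.0471.

\bibitem{Zhu} J.~Zhu, A quadratic Roth theorem for sets with large Hausdorff
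dimensions, arXiv preprint.

\end{thebibliography}

\end{document}
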